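\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\Gbar}{\overline{\mathcal G}}
\newcommand{\cK}{\mathcal K}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gS}{\mathfrak S}
\newcommand{\m}{\mathfrak m}
\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
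\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title{The Breuil--M\'ezard problem for local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the special fibres of the rings that parametrize Galois representations of a local function field coming from local shtukas of a given Hodge--Pink type. We prove that they are generically reduced in every rank, weight and characteristic, and we find all linear relations among their cycles. The proof also applies to Breuil--Kisin modules, and shows that for $p$ odd the Barsotti--Tate lifting rings of any dimension have generically reduced special fibre. These results follow from a uniqueness theorem for lattices in general \'etale $\varphi$-modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\rhobar:G_{\Q_p}\to\GL_2(\Fbar_p)$ be a continuous representation. Its crystalline lifts with Hodge--Tate weights $\{0,k-1\}$ are parametrized by a complete local ring. Breuil and M\'ezard \cite{BM} predicted the Hilbert--Samuel multiplicity of the special fibre of this ring in terms of the composition factors of $\mathrm{Sym}^{k-2}\Fbar_p^2$. Their question makes sense in any dimension and over any $p$-adic field. In geometric terms it asks for the multiplicity of each component of the special fibre, and for the linear relations among the resulting cycles as the weights vary. It presupposes a more basic question, whether $\rhobar$ has crystalline lifts at all, which Emerton and Gee answered in \cite{EG}.

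Now let $K$ be a finite extension of $\F_q((z))$. The role of the crystalline representations is played by the representations of $G_K$ that come from \emph{local shtukas} \cite{GL,Har}, such as the $z$-adic Tate module of a Drinfeld module with good reduction. The role of the Hodge--Tate weights is played by the \emph{Hodge--Pink type} $\lambda=(\lambda_\tau)$, which consists of $n$ integers for each embedding $\tau$ of $K$ into the coefficient field. Kim \cite{Kim} constructed the corresponding lifting rings $R^\lambda_{\rhobar}$; see also \cite[\S8]{HK}. Their generic fibres are studied in those papers. The Breuil--M\'ezard problem for their special fibres has, to our knowledge, remained open, without even a conjectural answer.

In this paper we solve it. Write $\varpi$ for a uniformizer of the coefficient ring. For each embedding $j$ of the residue field of $K$, let $\mu_j$ be the sum of the $\lambda_\tau$ with $\tau$ above $j$, and put $\mu(\lambda)=(\mu_j)_j$. The \emph{Kisin variety} $\cK_\mu(\rhobar)$ is the projective scheme of lattices of type at most $\mu$ in the \'etale $\varphi$-module of $\rhobar$. Precise definitions are in \S\ref{ss:lattices} and \S\ref{ss:rings}.

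\begin{ithm}[Multiplicity one, Theorem~\ref{thm:main}]\label{A}
For every $\rhobar:G_K\to\GL_n(\F)$ and every Hodge--Pink type $\lambda$, the ring $R^\lambda_{\rhobar}/\varpi$ is generically reduced. There are natural bijections between the irreducible components of $\Spec R^\lambda_{\rhobar}$, the irreducible components of $\Spec R^\lambda_{\rhobar}/\varpi$, and the connected components of $\cK_{\mu(\lambda)}(\rhobar)$.
\end{ithm}

There is no condition on $p$, on $n$, on the size or regularity of $\lambda$, or on the extension $K/\F_q((z))$, which may be inseparable.

Say that $\mu$ and $\mu'$ are \emph{equivalent} if there are integers $c_j$ with $\mu'_{j,i}=\mu_{j,i}+qc_{j-1}-c_j$ for all $i$ and $j$. Write $e(\cdot)$ for the Hilbert--Samuel multiplicity.

\begin{ithm}[Breuil--M\'ezard relations, Theorem~\ref{thm:BM}]\label{B}
The cycle of $R^\lambda_{\rhobar}/\varpi$ depends only on $\rhobar$ and on the equivalence class of $\mu(\lambda)$. There are no further relations: a finite sum $\sum_\lambda n_\lambda\,e(R^\lambda_{\rhobar}/\varpi)$ vanishes for all $\rhobar$ if and only if $\sum_{\mu(\lambda)\sim\mu}n_\lambda=0$ for every $\mu$.
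\end{ithm}

In the $p$-adic conjecture, each constituent of the reduction of an algebraic representation contributes to the cycle. Theorem~\ref{B} says that for local shtukas only the highest weight of $\bigotimes_\tau V_{\lambda_\tau}$ matters. The existence of lifts is also much easier than in the $p$-adic case. Every $\rhobar$ lifts to a local shtuka, and in large weight the determinant is the only obstruction to prescribing the type (Proposition~\ref{prop:lifts}).

Our arguments do not use the characteristic of the coefficient ring. They therefore also prove the following statement about $p$-adic fields.

\begin{ithm}[Barsotti--Tate lifting rings, Theorem~\ref{thm:BT}]\label{C}
Let $p>2$, let $K/\Q_p$ be a finite extension, and let $\rhobar:G_K\to\GL_n(\F)$ be continuous. For any Hodge type with weights in $\{0,1\}$, the crystalline lifting ring of $\rhobar$ of that type has generically reduced special fibre, and each of its irreducible components has irreducible special fibre.
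\end{ithm}

We do not treat non-trivial inertial types, or the smaller rings obtained by imposing a transversality condition on the Hodge--Pink lattice. We also make no claim about embedded components.

\subsection{The main ideas}
Following Kisin, one resolves $\Spec R^\lambda_{\rhobar}$ by a scheme of lattices. The special fibre of this resolution has the singularities of a Schubert variety, so it is reduced. This does not suffice, because the resolution could have degree greater than one over a component of the special fibre. Its fibres are Kisin varieties, which can be disconnected and of large dimension. What we have to show is that the Kisin variety of a \emph{general} lattice is a single reduced point.

We do this in two steps. A general lattice is triangular, and a calculation with extensions of rank one objects shows that an \'etale $\varphi$-module contains at most one general lattice, up to scaling. It remains to exclude a second lattice that is not general. A direct attack would require some control of all the other lattices, and for irregular weights the rank one calculation gives none. We count parameters instead. An isolated point of a Kisin variety is algebraic over the field of definition of any other point, and it is fixed by all automorphisms of the $\varphi$-module. So a second lattice has at least as many moduli as the general one, and no more automorphisms. This forces it to be general too.

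\subsection{Earlier work on generic reducedness}
The case $n=2$ and Hodge--Tate weights $\{0,1\}$ of the generic reducedness in Theorem~\ref{C} is due to Caraiani--Emerton--Gee--Savitt \cite[Thm.~4.6]{CEGS}, who also allow tame types. The strategy of proving that Kisin's resolution is birational on the special fibre is theirs. Boxer--Calegari--Gee--Newton--Thorne \cite[\S2]{BCGNT} prove generic reducedness for the crystalline rings of weights $\{0,1,\dots,n-1\}$ when $p>n$. For $n>2$ these are not among the rings considered here. We take from them the device of constraining an integral model by requiring the extensions between adjacent characters to be generic.

The resolution comes from \cite{Kis09}, and was adapted to equal characteristic in \cite{Kim}. The truncation lemma in \S\ref{ss:lattices} is due to Pappas--Rapoport \cite{PR09}. Hu and Pa\v{s}k\=unas \cite{HP} earlier exploited the tension between generic reducedness and the Cohen--Macaulay property that appears in Corollary~\ref{cor:CM}.

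\subsection{Notation}
Fix a power $q$ of a prime $p$, a finite extension $\F$ of $\F_q$, and integers $f,n\ge1$. The index $j$ runs over $\Z/f\Z$. For a ring $B$ we put
\[
\gS_B=\prod_j B[[u]],\qquad \varphi(x)_j=x_{j-1}(u^q).
\]
Thus $\varphi$ is $B$-linear. For $c\in\Z^f$ we write $u^c=(u^{c_j})_j$. The pole order of an element of $\gS_B[1/u]$, or of a matrix over this ring, is the largest pole order of its components.

We write cocharacters of $\GL_n$ as \emph{non-decreasing} $n$-tuples, and order them by dominance. A \emph{weight} $\mu=(\mu_j)_j$ is an $f$-tuple of these. We write $\Gr_{\le\mu}=\prod_j\Gr_{\le\mu_j}$ for the corresponding product of Schubert varieties in the affine Grassmannian over $\F$. It is geometrically irreducible and normal \cite[Thm.~8]{Fal}, of dimension
\[
D(\mu)=\sum_j\sum_{i<i'}(\mu_{j,i'}-\mu_{j,i}).
\]

\section{The general Kisin variety is a reduced point}\label{s:kisin}

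This section is pure semilinear algebra, and its aim is Theorem~\ref{thm:rigid}. In \S\ref{ss:lattices} we construct an irreducible variety $Y_\mu$ that parametrizes lattices of type at most $\mu$. In \S\ref{ss:rankone} we make the calculations in rank one. We use them in \S\ref{ss:general} to describe a dense open subset of $Y_\mu$, and in \S\ref{ss:count} we count parameters. Throughout, $L$ is an algebraically closed field containing $\Fbar$.

\subsection{Lattices and their moduli}\label{ss:lattices}
An \emph{\'etale $\varphi$-module} over $B$ is a finite projective $\gS_B[1/u]$-module $M$ with an isomorphism $\varphi^*M\cong M$. A \emph{lattice} in $M$ is a finite projective $\gS_B$-submodule $\gM$ with $\gM[1/u]=M$. We regard $\varphi^*\gM$ as a second lattice in $M$. Locally on $\Spec B$ we can choose a basis of $\gM$. The Frobenius then has a matrix $A\in\GL_n(\gS_B[1/u])$, and a change of basis $g$ replaces $A$ by $g^{-1}A\varphi(g)$.

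If $B$ is an $\F$-algebra, we say that $\gM$ has \emph{type $\le\mu$} if $A\gS_B^n\in\Gr_{\le\mu}(B)$. The \emph{Kisin variety} $\cK_\mu(M)$ is the functor of lattices of type $\le\mu$ in the base changes of $M$. We keep its natural scheme structure, which need not be reduced.

Only finitely many weights occur in any argument. We fix an integer $b\ge1$ that bounds the absolute values of their entries, and an integer $N>2b$. The matrices $A$ and $A^{-1}$ then have pole order at most $b$.

Suppose that $A$ and $A'$ are two such matrices and that $gA'=A\varphi(g)$. If $g$ has pole order $r>0$, then $qr\le r+2b$, so $r\le2b$. Hence, once $M$ has one lattice $\gM$ of any of our types, every point of $\cK_\mu(M)$ lies between $u^{2b}\gM$ and $u^{-2b}\gM$. So $\cK_\mu(M)$ is a closed subscheme of a Grassmannian, and is projective over $B$.

Let $H$ be the group scheme $B\mapsto\GL_n(\gS_B)$, let $H_N$ be the kernel of reduction modulo $u^N$, and let $G=H/H_N$. Let $Y_\mu$ be the quotient of the scheme of matrices of type $\le\mu$ by left multiplication by $H_N$. Transposition identifies $Y_\mu$ with a $G$-torsor over $\Gr_{\le\mu}$. It is therefore a normal, geometrically irreducible variety of dimension $D(\mu)+\dim G$.

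\begin{lem}[{cf.\ \cite[\S2]{PR09}}]\label{lem:trunc}
If $A$ has type $\le\mu$, then $g\mapsto g^{-1}A\varphi(g)$ is a bijection from $H_N(B)$ to $H_N(B)A$.
\end{lem}

\begin{proof}
The map $X\mapsto A\varphi(X)A^{-1}$ takes matrices divisible by $u^r$ to matrices divisible by $u^{qr-2b}$, and $qr-2b>r$ for $r\ge N$. In particular $g^{-1}A\varphi(g)\in H_N(B)A$. For $k\in H_N(B)$, the equation $g^{-1}A\varphi(g)=kA$ says that $g$ is a fixed point of $g\mapsto A\varphi(g)A^{-1}k^{-1}$. This map is a $u$-adic contraction of $H_N(B)$.
\end{proof}

It follows that $G$ acts on $Y_\mu$ by $\varphi$-conjugation. The orbits in $Y_\mu(L)$ are the isomorphism classes of lattices $\gM$ of type $\le\mu$ over $L$, and $\Aut(\gM)$ maps bijectively to the stabilizer.

An endomorphism of $M=\gM[1/u]$ has pole order at most $2b$. By the estimate in the proof above, it vanishes if it is divisible by $u^N$. So $\End(\gM)\subseteq\End(M)$ are finite-dimensional $L$-algebras. Their unit groups $\Aut(\gM)\subseteq\Aut(M)$ are therefore \emph{connected} algebraic groups, and the orbit of $\gM$ has dimension $\dim G-\dim\Aut(\gM)$.

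\subsection{Extensions of rank one $\varphi$-modules}\label{ss:rankone}

\begin{lem}\label{lem:poles}
Let $\gamma\in(L^\times)^f$, $m\in\Z_{\ge0}^f$ and $x\in\gS_L[1/u]$.
\begin{enumerate}
\item If $\varphi(x)-\gamma u^mx\in\gS_L$, then $x\in\gS_L$.
\item Suppose that $\prod_j\gamma_j\ne1$ or that $m=0$. If $\gamma u^m\varphi(x)-x\in\gS_L$, then $x\in\gS_L$.
\item If $\prod_j\gamma_j\ne1$, then $\gamma u^m\varphi-1$ is bijective on $\gS_L$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x$ has pole order $r>0$, then $\varphi(x)$ has pole order $qr>r$. This proves (1), and also (2) when $m=0$.

For the rest of (2), let $S$ be the finite set of pairs $(j,r)$ with $r<0$ such that $u^r$ occurs in $x_j$. Put $\theta(j,r)=(j+1,qr+m_{j+1})$. The hypothesis gives $S\subseteq\theta(S)$, so $\theta$ permutes $S$. The map $\theta^f$ acts on exponents by an affine map of slope $q^f>1$, so each of its periodic points is fixed. If $S$ is non-empty, comparing coefficients around a cycle of length $f$ gives $\prod_j\gamma_j=1$.

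For (3), the operator $\gamma u^m\varphi$ is topologically nilpotent on $u\gS_L$. On $\gS_L/u\gS_L$ its $f$-th power is the scalar $0$ or $\prod_j\gamma_j$.
\end{proof}

Let $Q$ be an \'etale $\varphi$-module of rank one over $L$. Any lattice in $Q$ has a generator $\epsilon$ with $\varphi(\epsilon)=\gamma u^{-m}\epsilon$, where $\gamma\in(L^\times)^f$ and $m\in\Z^f$. The element $a(Q)=\prod_j\gamma_j$ depends only on $Q$. Put $H^1(Q)=Q/(\varphi-1)Q$. If $Q=\Hom(Q_2,Q_1)$, this group classifies the extensions of $Q_2$ by $Q_1$.

We call a lattice $\Lambda\subset Q$ \emph{expanding} if $\Lambda\subseteq\varphi^*\Lambda$, that is, if all $m_j\ge0$. In that case we write $H^1_\Lambda$ for the image of $\varphi^*\Lambda$ in $H^1(Q)$.

\begin{defn}
Let $\Lambda$ be expanding. A class $\xi\in H^1_\Lambda$ is \emph{$\Lambda$-generic} if $\xi\ne0$ and every expanding lattice $\Lambda'$ with $\xi\in H^1_{\Lambda'}$ contains $\Lambda$.
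\end{defn}

\begin{lem}\label{lem:ext}
Suppose that $a(Q)\ne1$, that $\Lambda$ is expanding, and that $m\ne0$. Then $H^1_\Lambda$ has a finite basis of monomials, and every class whose coordinates in this basis are all non-zero is $\Lambda$-generic.
\end{lem}

\begin{proof}
Write $(j,r)$ for the monomial $u^r\epsilon$ in the $j$-th component. Up to a scalar, $\varphi$ takes $(j,r)$ to $(j+1,qr-m_{j+1})$. Put $\alpha_j=\sum_{k\ge1}m_{j+k}q^{-k}>0$, so that $\alpha_{j+1}=q\alpha_j-m_{j+1}$. Then $\varphi$ multiplies $r-\alpha_j$ by $q$.

On the closed span of the monomials with $r>\alpha_j$, the operator $\varphi$ is topologically nilpotent. On the span of those with $r=\alpha_j$, its $f$-th power is $a(Q)\ne1$. So $\varphi-1$ is bijective on both. The span of the monomials with $r<\alpha_j$ is a free $L[\varphi]$-module on those which are not in the image of $\varphi$. Putting $s=r+m_j$, we see that $H^1(Q)$ has a basis indexed by the pairs $(j,s)$ with $s<q\alpha_{j-1}$ and $q\nmid s$.

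Let $\Lambda'=u^c\Lambda$ be expanding. If the image under $\varphi$ of a monomial lies in $\varphi^*\Lambda'$, then the monomial lies in $\Lambda'\subseteq\varphi^*\Lambda'$. Hence $H^1_{\Lambda'}$ is spanned by the basis vectors with
\[
qc_{j-1}<s<q\alpha_{j-1}.
\]
Taking $c=0$ gives the required basis of $H^1_\Lambda$. It is not empty: if $m_j\ge1$, then $q\alpha_{j-1}=m_j+\alpha_j>1$, so it contains $(j,1)$.

The numbers attached to $\Lambda'$ in place of the $\alpha_j$ are the $\alpha_j-c_j$. These are non-negative because $\Lambda'$ is expanding. If $\Lambda'$ does not contain $\Lambda$, then $c_{j-1}\ge1$ for some $j$, and so $\alpha_{j-1}\ge1$. Thus $(j,1)$ belongs to the basis of $H^1_\Lambda$ and not to that of $H^1_{\Lambda'}$.
\end{proof}

\subsection{General lattices}\label{ss:general}
Partition $\{1,\dots,n\}$ into consecutive intervals, the \emph{blocks} of $\mu$, by putting $i$ and $i'$ in the same block if $\mu_{j,i}=\mu_{j,i'}$ for all $j$. For $a=(a_1,\dots,a_n)\in(L^\times)^n$, let $d(a)$ be the diagonal matrix whose $i$-th entry $d_i$ has components $a_iu^{\mu_{0,i}}$ for $j=0$ and $u^{\mu_{j,i}}$ for $j\ne0$.

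Suppose that the $a_i$ are pairwise distinct. Consider a lattice $\gM$ with basis $e_1,\dots,e_n$ and matrix $d(a)v$, where $v\in\GL_n(\gS_L)$ is upper triangular and its diagonal blocks are identity matrices. This lattice has type exactly $\mu$. The composition factors $M_1,\dots,M_n$ of $M=\gM[1/u]$ have rank one. They are pairwise non-isomorphic, because $a(M_i)=a_i$.

Call $(i,i')$ \emph{adjacent} if $i'$ lies in the block that follows the block of $i$. For such a pair, $e_i$ and $e_{i'}$ span a subquotient of $M$ which is an extension of $M_{i'}$ by $M_i$. The map $e_{i'}\mapsto e_i$ generates an expanding lattice $\Lambda_{ii'}\subset\Hom(M_{i'},M_i)$ which satisfies the hypotheses of Lemma~\ref{lem:ext}. The class $\xi_{ii'}$ of the extension is represented by $d_iv_{ii'}d_{i'}^{-1}\in\varphi^*\Lambda_{ii'}$.

\begin{defn}
A lattice over $L$ is \emph{general of weight $\mu$} if it has a basis as above in which $\xi_{ii'}$ is $\Lambda_{ii'}$-generic for every adjacent pair $(i,i')$.
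\end{defn}

\begin{prop}\label{prop:dense}
There is a dense open $G$-stable subset $Y_\mu^\circ\subseteq Y_{\mu,\Fbar}$ such that, for every $L$, each lattice $\gM$ in $Y^\circ_\mu(L)$ is general of weight $\mu$ and is an isolated reduced point of $\cK_\mu(\gM[1/u])$.
\end{prop}

\begin{proof}
We compute at $A_0=d(a)$, where the $a_i\in\Fbar^\times$ are distinct. This is a smooth point of $Y_\mu$. Put $\mathfrak h=M_n(\gS_{\Fbar})$. A first order deformation $(1+\varepsilon Z)A_0$ has type $\le\mu$ exactly when
\[
Z\in\mathfrak h^+:=\mathfrak h+A_0\mathfrak hA_0^{-1}.
\]
So the tangent space of $Y_\mu$ is $\mathfrak h^+/u^N\mathfrak h$. The $(i,i')$ entry of $\mathfrak h^+$ is $d_id_{i'}^{-1}\gS_{\Fbar}$ if the block of $i$ precedes that of $i'$, and is $\gS_{\Fbar}$ otherwise. We call entries of the first kind \emph{upper}. The change of basis $1+\varepsilon X$ gives $Z=A_0\varphi(X)A_0^{-1}-X$, with entries
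\[
Z_{ii'}=d_id_{i'}^{-1}\varphi(X_{ii'})-X_{ii'}.
\]

If $X\in\mathfrak h[1/u]$ and $Z\in\mathfrak h^+$, then $X\in\mathfrak h$. For the upper entries this is Lemma~\ref{lem:poles}(1), and for the others it is Lemma~\ref{lem:poles}(2). So the Kisin variety of $A_0$ has zero tangent space at the standard lattice. By semicontinuity the same holds on a dense open subset of $Y_\mu$.

Now let $W$ be the smooth irreducible variety of pairs $(a,v)$ as above in which the entries of $v$ are polynomials of degree less than a large constant. We claim that the map $G\times W\to Y_\mu$ has surjective differential at $(1,a,1)$. Varying $v$ gives the upper entries. By Lemma~\ref{lem:poles}(3), varying the element of $G$ gives the remaining off-diagonal entries. On a diagonal entry, the image of $\varphi-1$ consists of the elements whose constant terms sum to zero, and varying $a_i$ supplies a complement. This proves the claim, so the map is dominant.

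Each coordinate of $\xi_{ii'}$ in the basis of Lemma~\ref{lem:ext} is a non-zero regular function on $W$. So the lattice is general on a dense open subset $W^\circ$. The image of $G\times W^\circ$ is dense and constructible, and hence contains a dense open set. We intersect this with the open set found above and take the union of its $G$-translates.
\end{proof}

\begin{prop}\label{prop:unique}
Let $\gM$ and $\gM'$ be lattices in the same \'etale $\varphi$-module $M$ over $L$, general of weights $\mu$ and $\mu'$. Then $\gM'=u^c\gM$ for some $c\in\Z^f$. In particular $\mu'\sim\mu$, and if $\mu'=\mu$ then $\gM'=\gM$.
\end{prop}

\begin{proof}
Since $M$ is multiplicity free, a submodule is determined by its set of composition factors. For $i\ne i'$, write $i\prec i'$ if every submodule that has $M_{i'}$ as a factor also has $M_i$ as a factor. Adjacent pairs satisfy $i\prec i'$, since a submodule violating this would split $\xi_{ii'}$. On the other hand, $e_{i'}$ and the earlier blocks span a submodule. So $i\prec i'$ if and only if the block of $i$ precedes that of $i'$.

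The relation $\prec$ depends only on $M$. Thus $\mu$ and $\mu'$ have the same blocks, and after reordering the basis of $\gM'$ within each block we have $a_i'=a_i$. The matrix $g$ that expresses the basis of $\gM'$ in terms of that of $\gM$ preserves the submodules just described. It is therefore upper triangular, and its diagonal blocks are diagonal.

Each diagonal entry satisfies $g_{ii}d_i'=d_i\varphi(g_{ii})$. This forces $g_{ii}$ to be a scalar in $L^\times$ times $u^{c(i)}$, where
\[
\mu'_{j,i}=\mu_{j,i}+qc(i)_{j-1}-c(i)_j .
\]
These equations determine $c(i)\in\Z^f$, so $c(i)$ is constant on each block. If $(i,i')$ is adjacent, then $\xi_{ii'}$ is generic both for $\Lambda_{ii'}$ and for $u^{c(i)-c(i')}\Lambda_{ii'}$. Each of these lattices thus contains the other, and $c(i)=c(i')$. After scaling $\gM'$ and its basis, we may assume that all $g_{ii}=1$, and so that $\mu'=\mu$.

It remains to see that $g$ is integral. Write $dv$ and $dv'$ for the two matrices, so that
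\[
v\,\varphi(g)=(d^{-1}gd)\,v'.
\]
We argue by induction on the distance between the blocks of $i$ and $i'$, for $i<i'$. Conjugation by $d^{-1}$ multiplies the upper entries by elements of $\gS_L$. So the inductive hypothesis and the $(i,i')$ entry of the equation give $\varphi(g_{ii'})-d_i^{-1}d_{i'}g_{ii'}\in\gS_L$. Lemma~\ref{lem:poles}(1) shows that $g_{ii'}\in\gS_L$.
\end{proof}

\subsection{Counting parameters}\label{ss:count}
For a lattice $\gM$ over $L$, let $t(\gM)$ be the least transcendence degree over $\Fbar$ of an algebraically closed subfield of $L$ to which $\gM$ descends. By Lemma~\ref{lem:trunc}, a lattice descends to such a subfield exactly when its orbit has a point over that subfield.

\begin{prop}\label{prop:count}
Let $\gM$ correspond to a point $y\in Y_\mu(L)$ lying over the generic point. If $D(\mu')\le D(\mu)$, then every lattice $\gM'$ of type $\le\mu'$ in $M=\gM[1/u]$ is general of weight $\mu'$.
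\end{prop}

\begin{proof}
Let $O\subseteq Y_{\mu,L}$ and $O'\subseteq Y_{\mu',L}$ be the orbits of $\gM$ and $\gM'$. By Proposition~\ref{prop:dense}, $\gM$ is an isolated point of $\cK_\mu(M)$. This has two consequences.

First, if $\gM'$ descends to an algebraically closed field $L_0$, then so do $M$ and $\cK_\mu(M)$. Isolated points of an $L_0$-scheme of finite type are defined over $L_0$. So $t(\gM)\le t(\gM')$.

Second, the connected group $\Aut(M)$ acts on $\cK_\mu(M)$ and must fix $\gM$. Hence $\Aut(\gM')\subseteq\Aut(M)=\Aut(\gM)$, and $\dim O\le\dim O'$.

If $\gM$ descends to $L_0$, then $y$ lies on an $L_0$-variety of dimension $\dim O$. As $y$ is generic, it follows that
\[
\dim Y_\mu\le t(\gM)+\dim O\le t(\gM')+\dim O'.
\]

Suppose that $\gM'$ is not general. Then $O'\subseteq Z_L$, where $Z$ is the complement of $Y^\circ_{\mu'}$. Choose an affine open subset of $Y_{\mu',\Fbar}$ that meets $O'$, and embed it in an affine space. A general affine subspace of codimension $\dim O'$ meets $O'$, and meets $Z$ in dimension at most $\dim Z-\dim O'$. We can choose such a subspace over $\Fbar$, because the $\Fbar$-points are dense in the $L$-variety of affine subspaces. A point of $O'$ on it shows that $t(\gM')\le\dim Z-\dim O'$. Therefore
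\[
\dim Y_\mu\le\dim Z<\dim Y_{\mu'},
\]
which contradicts $D(\mu')\le D(\mu)$.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $\mu$ be a weight.
\begin{enumerate}
\item Over a dense open subset of $Y_\mu$, the Kisin variety $\cK_\mu$ is a single reduced point.
\item If $D(\mu')\le D(\mu)$ and $\mu'\not\sim\mu$, then $\cK_{\mu'}$ is empty over a dense open subset of $Y_\mu$.
\end{enumerate}
\end{thm}

\begin{proof}
At the geometric generic point, both statements follow from Propositions \ref{prop:dense}, \ref{prop:unique} and~\ref{prop:count}. Over an affine open subset of $Y_\mu$ we can choose a universal matrix, and the Kisin varieties are then the fibres of a projective morphism. Having an empty fibre, and having a fibre of length at most one, are open conditions on the base.
\end{proof}

\section{The special fibres of the lifting rings}\label{s:rings}

We now pass from the generic point of $Y_\mu$ to the lifting ring of an arbitrary $\rhobar$. We treat local shtukas and Breuil--Kisin modules together.

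\subsection{Recollections on lifting rings}\label{ss:rings}
Let $F$ be $\F_q((z))$ or $\Q_p$, with $q=p$ in the second case. Let $K/F$ be a finite extension with uniformizer $\pi$ and residue field $k$ of degree $f$ over $\F_q$. We define a group $\Gamma$, a ring $\gS$ with a Frobenius, and an element $P\in\gS$ as follows.
\begin{itemize}
\item If $F=\F_q((z))$, then $\Gamma=G_K$. We identify $\cO_K$ with $k[[u]]$ by $u=\pi$, and write $\zeta\in k[[u]]$ for the image of $z$. We put $\gS=k[[u]][[z]]$ and $P=z-\zeta$. The Frobenius is the $q$-th power map on $k[[u]]$ and fixes $z$.
\item If $F=\Q_p$, then $\Gamma=G_{K_\infty}$ with $K_\infty=K(\pi^{1/p^\infty})$. We put $\gS=W(k)[[u]]$ with $\varphi(u)=u^p$, and $P$ is the Eisenstein polynomial of $\pi$.
\end{itemize}
Let $E/F$ be a finite extension containing a normal closure of $K$. Write $\cO$ for its ring of integers, $\varpi$ for a uniformizer and $\F$ for its residue field. In both cases $\gS\otimes_{\cO_F}\cO=\gS_\cO$, where the factors are indexed by the $\F_q$-embeddings of $k$ into $\F$. Up to a unit, $P_j$ is a distinguished polynomial. Its distinct roots are the $\tau(\pi)$, for the $F$-embeddings $\tau:K\to E$ above $j$.

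For an $\cO$-algebra $B$ of finite cardinality, the continuous representations of $\Gamma$ on free $B$-modules of rank $n$ are equivalent to the \'etale $\varphi$-modules of rank $n$ over $B$; see \cite{Fon}, \cite[\S1.2]{Kis09} and \cite{HK}. We use the covariant equivalence. If $\overline M$ corresponds to $\rhobar:\Gamma\to\GL_n(\F)$, we put $\cK_\mu(\rhobar)=\cK_\mu(\overline M)$.

Let $\lambda=(\lambda_\tau)$ be a collection of cocharacters, and let $\mu=\mu(\lambda)$ be given by $\mu_j=\sum_{\tau\mid j}\lambda_\tau$. Let $\rho$ be a representation of $\Gamma$ over the integers $\cO'$ of a finite extension of $E$. We say that $\rho$ has \emph{type $\lambda$} if, after possibly enlarging $\cO'$, it comes from a free $\gS_{\cO'}$-module $\gM$ with an isomorphism $\varphi^*\gM[1/P]\cong\gM[1/P]$ whose elementary divisors at $u=\tau(\pi)$ are $\lambda_\tau$. In equal characteristic $\gM$ is a local shtuka with coefficients in $\cO'$, and $\lambda$ is its Hodge--Pink type.

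Multiplying the Frobenius by a power of $P$ twists $\rho$ by a character. We can therefore assume that the entries of the finitely many $\lambda$ under consideration lie in an interval $[0,h]$. A representation of $\Gamma$ on a finite $\cO_F$-module has \emph{height $\le h$} if its $\varphi$-module is generated by a finite $\gS$-submodule $\gM$ with $P^h\gM\subseteq\varphi^*\gM\subseteq\gM$. We use the following theorem of Kim, which holds in both cases (\cite[\S1, \S4]{Kim}; see also \cite[\S8]{HK}).

\begin{thm}[Kim]
If $\rhobar$ has height $\le h$, then its lifts of height $\le h$ to Artin local $\cO$-algebras are pro-represented by a complete Noetherian local $\cO$-algebra $(R^{\le h},\m)$.
\end{thm}

We put $R^{\le h}=0$ if $\rhobar$ does not have height $\le h$. We define $R^\lambda_{\rhobar}$ to be the reduced $\cO$-flat quotient of $R^{\le h}$ given by the Zariski closure of the lifts of type $\lambda$.

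\subsection{Local models and the Kisin resolution}
The product $\prod_\tau\Gr_{\le\lambda_\tau,E}$ is a closed subvariety of the Grassmannian of submodules of $(\gS_\cO/P^h)^n[1/\varpi]$. Let $X^\lambda$ be its closure in the corresponding Grassmannian over $\cO$. It is stable under $\GL_n(\gS_\cO/P^h)$. The next lemma is well known in the theory of local models. We recall the proof, to show that it needs no hypothesis on $K/F$.

\begin{lem}\label{lem:model}
The special fibre of $X^\lambda$ is $\Gr_{\le\mu}$ as a scheme.
\end{lem}

\begin{proof}
Order the embeddings $\tau$. Let $\widetilde X$ be the $\cO$-scheme of chains of lattices in which the step indexed by $\tau$ is a modification of type $\le\lambda_\tau$ at $u=\tau(\pi)$. It is an iterated locally trivial fibration in Schubert schemes. These are flat over $\cO$, and their fibres are the Schubert varieties \cite[Thm.~8]{Fal}. Passing to the last lattice of a chain gives a map $\psi:\widetilde X\to X^\lambda$. It is an isomorphism over $E$, because the $\tau(\pi)$ above each $j$ are distinct.

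On the special fibre $\psi$ is the convolution map onto $\Gr_{\le\mu}$, and $R\psi_*\cO=\cO$. Indeed, the Bott--Samelson variety of a concatenation of words maps to both the source and the target. Each of these two maps takes the structure sheaf to the structure sheaf and has no higher direct images (\cite{Fal}, \cite[\S\S8--9]{PR08}).

Let $\mathcal L$ be an ample line bundle on the Grassmannian. Flatness gives
\[
\chi(X^\lambda_\F,\mathcal L^r)=\chi(\widetilde X_E,\psi^*\mathcal L^r)=\chi(\widetilde X_\F,\psi^*\mathcal L^r)=\chi(\Gr_{\le\mu},\mathcal L^r)
\]
for all $r$. So the closed subscheme $\Gr_{\le\mu}\subseteq X^\lambda_\F$ has the same Hilbert polynomial as $X^\lambda_\F$, and the two are equal.
\end{proof}

Over $R^{\le h}/\m^r$, consider the lattices $\gM$ in the universal \'etale $\varphi$-module for which $\varphi^*\gM\subseteq\gM$ is, in any local basis of $\gM$, a point of $X^\lambda$. By Kisin's construction (\cite[\S2.1]{Kis09}, \cite{Kim}) they are represented by projective schemes with compatible ample line bundles. These algebraize to a projective morphism
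\[
\Theta:\cG\to\Spec R^{\le h}.
\]
Put $\Gbar=\cG\otimes_\cO\F$. By Lemma~\ref{lem:model}, the lattices parametrized by $\Gbar$ modulo $\m^r$ are exactly those of type $\le\mu$. In particular the closed fibre of $\Theta$ is $\cK_\mu(\rhobar)$.

Grothendieck's existence theorem algebraizes the truncations of the universal lattice, together with their Frobenius maps. So $\Gbar$ carries a lattice $\gM^{\mathrm{univ}}$ of type $\le\mu$. The same theorem gives an isomorphism of $\Gbar$-schemes
\begin{equation}\label{eq:fibre}
\Gbar\times_{R^{\le h}}\Gbar\cong\cK_\mu(\gM^{\mathrm{univ}}[1/u]),
\end{equation}
since both sides are projective over $R^{\le h}$ and represent the same functor modulo each $\m^r$.

\begin{prop}\label{prop:res}\leavevmode
\begin{enumerate}
\item The scheme $\cG$ is flat over $\cO$, and both $\cG$ and $\Gbar$ are normal.
\item At each generic point of $\Gbar$, the lattice $\gM^{\mathrm{univ}}$ becomes isomorphic, over an extension field, to the lattice given by the generic point of $Y_\mu$.
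\item The scheme-theoretic image of $\Theta$ is $\Spec R^\lambda_{\rhobar}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cG'\to\cG$ be the torsor of bases of $\gM/P^h\gM$, and let $\cG''\to\Gbar$ be the torsor of bases of $\gM/u^N\gM$. The position of $\varphi^*\gM$ defines a map $\cG'\to X^\lambda$. By Lemma~\ref{lem:trunc}, the matrix of Frobenius defines a map $\cG''\to Y_\mu$.

Both maps are formally smooth at the closed points above $\m$. To see this, let $B\to B/I$ be a surjection of finite local rings, and take a $B/I$-point of the source together with a lift to $B$ of its image. Choose a basis of the lattice that lifts the given truncated basis, and let $A$ be its matrix. In either case $A$ lifts to a matrix over $B$ with the prescribed image. This matrix defines an \'etale $\varphi$-module over $B$ with a lattice, and so a representation of height $\le h$ that lifts the given one. Lifting the framing gives the required $B$-point.

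Every closed point $x$ of $\cG$ lies above $\m$. At such a point we deduce that $\cO_{\cG,x}$ is flat over $\cO$. Lemma~\ref{lem:model} and the normality of the completed local rings of $\Gr_{\le\mu}$ show that $\cO_{\cG,x}/\varpi$ is normal. Hence $\cO_{\cG,x}$ is normal as well, which proves (1).

A generic point of $\Gbar$ specializes to a closed point $x$. Choose a closed point $x''$ in the fibre of $\cG''$ over $x$. Its local ring is flat over both $\Gbar$ and $Y_\mu$. It therefore has a minimal prime above the given generic point, and this prime maps to the generic point of $Y_\mu$. This proves (2).

The same argument with $\cG'$ shows that the open subset of $\cG[1/\varpi]$ on which the type is exactly $\lambda$ is dense in $\cG$. The scheme $\cG[1/\varpi]$ is Jacobson, and its closed points are defined over finite extensions of $E$. By properness they extend to the rings of integers. So a dense set of points of $\cG$ maps to lifts of type $\lambda$. Conversely, every lift of type $\lambda$ comes from a point of $\cG$. As $\cG$ is reduced, (3) follows.
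\end{proof}

Part (3) also shows that $R^\lambda_{\rhobar}$ is compatible with enlarging $\cO$.

\subsection{Generic reducedness}

\begin{thm}\label{thm:main}
For every $\rhobar$ and $\lambda$, the map $\Theta:\cG\to\Spec R^\lambda_{\rhobar}$ is an isomorphism over an open set containing the generic points of $\Spec R^\lambda_{\rhobar}/\varpi$. In particular $R^\lambda_{\rhobar}/\varpi$ is generically reduced.

Passing to the special fibre is a bijection from the irreducible components of $\Spec R^\lambda_{\rhobar}$ to those of $\Spec R^\lambda_{\rhobar}/\varpi$. Both sets are in natural bijection with $\pi_0(\cK_{\mu(\lambda)}(\rhobar))$.
\end{thm}

\begin{proof}
Let $\eta$ be a generic point of $\Gbar$ and let $y=\Theta(\eta)$. By \eqref{eq:fibre}, the base change of $\Theta^{-1}(y)$ to the residue field of $\eta$ is the Kisin variety of $\gM^{\mathrm{univ}}_\eta$. By Proposition~\ref{prop:res}(2) and Theorem~\ref{thm:rigid}(1), this is a single reduced point. So $\Theta^{-1}(y)=\Spec\kappa(y)$.

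A proper morphism with such a fibre is finite over a neighbourhood of $y$. By Nakayama's lemma it is a closed immersion over a smaller neighbourhood. Since $\Theta$ is scheme-theoretically dominant, it is an isomorphism there. Every generic point of $\Spec R^\lambda_{\rhobar}/\varpi$ has the form $\Theta(\eta)$, and $\Gbar$ is reduced. This proves the first two assertions.

We have also shown that $\Theta$ is a bijection from the generic points of $\Gbar$ to those of $\Spec R^\lambda_{\rhobar}/\varpi$. By normality, the irreducible components of $\cG$ and of $\Gbar$ are their connected components. Each component of $\cG$ meets $\Gbar$, and so contains some $\eta$. Hence $\Theta$ is also a bijection from the generic points of $\cG$ to those of $\Spec R^\lambda_{\rhobar}$. Finally, $\cG$ and $\Gbar$ are proper over a complete local ring and have the same closed fibre. Therefore $\pi_0(\cG)=\pi_0(\Gbar)=\pi_0(\cK_\mu(\rhobar))$.
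\end{proof}

\section{Applications}

\subsection{The Breuil--M\'ezard relations}
We enlarge the coefficients as needed, so that $\rhobar$ can be any continuous representation $\Gamma\to\GL_n(\Fbar)$. The zero ring has multiplicity zero.

\begin{thm}\label{thm:BM}
Let $n_\lambda$ be integers, almost all zero. The following are equivalent.
\begin{enumerate}
\item For every weight $\mu$, we have $\sum_{\mu(\lambda)\sim\mu}n_\lambda=0$.
\item For every $\rhobar$, the cycle $\sum_\lambda n_\lambda[\Spec R^\lambda_{\rhobar}/\varpi]$ on $\Spec R^{\le h}$ is zero.
\item For every $\rhobar$, we have $\sum_\lambda n_\lambda\,e(R^\lambda_{\rhobar}/\varpi)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, the cycle and the multiplicity of $R^\lambda_{\rhobar}/\varpi$ are those of its reduced quotient. The spectrum of this quotient is the image of $\Gbar$, and $\Gbar$ depends only on $\mu(\lambda)$. Moreover $\gM\mapsto u^c\gM$ identifies the schemes $\Gbar$ attached to equivalent weights. So (1) implies (2) and (3).

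Suppose that (1) fails. Among the equivalence classes with non-zero total coefficient, choose a class $[\mu]$ with $D(\mu)$ maximal. By Theorem~\ref{thm:rigid}(2), there is a point of $Y_\mu(\Fbar)$ at which $\cK_{\mu'}$ is empty for all the other such classes $[\mu']$. It is represented by a matrix over a finite field, and so gives a representation $\rhobar$. For this $\rhobar$, the class $[\mu]$ makes a non-zero contribution to the sums in (2) and (3), and every other class contributes zero.
\end{proof}

\subsection{Lifts of prescribed type}
Write $|\lambda|$ for the rank one type obtained by summing the entries of each $\lambda_\tau$.

\begin{prop}\label{prop:lifts}
A representation $\rhobar$ has a lift of type $\lambda$ if and only if $\cK_{\mu(\lambda)}(\rhobar)$ is non-empty. In particular every $\rhobar$ has a lift of some type.

Moreover, there is a constant $C$, depending on $\rhobar$, with the following property. If $\mu=\mu(\lambda)$ satisfies $\mu_{j,n}-\mu_{j,1}\ge C$ for all $j$, then $\rhobar$ has a lift of type $\lambda$ if and only if $\det\rhobar$ has a lift of type $|\lambda|$.
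\end{prop}

\begin{proof}
The first statement follows from Proposition~\ref{prop:res}(3). Any lattice $\gM\subset\overline M$ has some type $\nu$, and $\nu=\mu(\lambda)$ for a suitable $\lambda$. This gives the second statement.

For the last one, the condition on the determinant is clearly necessary. By the first statement in rank one, it says that $\sum_i(\mu_{j,i}-\nu_{j,i})=qc_{j-1}-c_j$ for some $c\in\Z^f$. Write $c=nc'+c''$ with $0\le c_j''<n$. For each of the finitely many possible $c''$, fix a sublattice $\gM''\subseteq\gM$ of colength $c''_j$ in the $j$-th component. Let $\nu'$ be the type of $u^{c'}\gM''$. Then $\nu'_j$ and $\mu_j$ have the same sum, and $\nu'_{j,n}-\nu'_{j,1}$ is bounded by a constant $C_0$ that does not depend on $\lambda$.

For a non-decreasing tuple $x$ with mean $\bar x$, and $0<l<n$, we have
\[
n\sum_{i>l}(x_i-\bar x)=\sum_{i\le l<i'}(x_{i'}-x_i).
\]
The right hand side is at least $C$ for $x=\mu_j$, and at most $n^2C_0$ for $x=\nu_j'$. So $\nu'\le\mu$ if we take $C=n^2C_0$.
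\end{proof}

\subsection{Barsotti--Tate lifting rings and singularities}
We normalize Hodge--Tate weights so that the cyclotomic character has weight $-1$.

\begin{thm}\label{thm:BT}
Let $p>2$, let $K/\Q_p$ be finite, and let $\rhobar:G_K\to\GL_n(\F)$ be continuous. Let $\lambda$ have entries in $\{0,1\}$, and let $R^{\mathrm{cris},\lambda}_{\rhobar}$ be the crystalline lifting ring of Hodge type $\lambda$. If this ring is non-zero, then it satisfies all the conclusions of Theorem~\ref{thm:main}.
\end{thm}

\begin{proof}
Consider the category of finite representations of $G_K$ of $p$-power order whose duals come from finite flat group schemes over $\cO_K$. It contains $\rhobar$, as the ring is non-zero. For $p>2$, restriction to $\Gamma=G_{K_\infty}$ is an equivalence from this category to the category of finite representations of height $\le1$. Essential surjectivity is the classification of finite flat group schemes in \cite{Kis06}, and full faithfulness is \cite[Thm.~3.4.3]{Bre}.

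So the lifts of $\rhobar$ in this category are pro-represented by the ring $R^{\le1}$ of $\rhobar|_\Gamma$. Its points in characteristic zero are the crystalline lifts with weights in $\{0,1\}$, and the Hodge type of such a lift is the type of its Breuil--Kisin module \cite{Kis06}. The crystalline lifting ring is $\cO$-flat and reduced \cite[Thm.~3.3.8]{Kis08}. Hence $R^{\mathrm{cris},\lambda}_{\rhobar}=R^\lambda_{\rhobar|_\Gamma}$.
\end{proof}

We end with a consequence that holds in both characteristics.

\begin{cor}\label{cor:CM}
The ring $R^\lambda_{\rhobar}$ is regular in codimension one. If it is non-zero and Cohen--Macaulay, then it is a normal domain and $\cK_{\mu(\lambda)}(\rhobar)$ is connected.
\end{cor}

\begin{proof}
After inverting $\varpi$, the map $\Theta$ is a closed immersion (\cite[Prop.~1.6.4]{Kis08}, and \cite{Kim} in equal characteristic). Together with Theorem~\ref{thm:main}, this shows that $\Theta$ is an isomorphism over every point of codimension at most one. The first claim now follows from the normality of $\cG$. The second follows from Serre's criterion and Theorem~\ref{thm:main}.
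\end{proof}

\begin{rem}
Take $f=1$, $n=2$ and $\mu=(0,2q-2)$, and let $\rhobar$ be the sum of two distinct unramified characters. Then $\overline M$ has a basis with $\varphi(e_i)=a_ie_i$ and $a_1\ne a_2$. The lattice $\langle e_1,u^2e_2\rangle$ is an isolated point of $\cK_\mu(\rhobar)$, by the proof of Proposition~\ref{prop:dense}. The lattice $\langle ue_1,ue_2\rangle$ is another point. So $R^\lambda_{\rhobar}$ is not Cohen--Macaulay for any $\lambda$ with $\mu(\lambda)=\mu$. The usual passage from generic reducedness to reducedness is therefore not available in general.
\end{rem}

\end{document}
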